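\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gen}{gen}

\begin{document}

\title{Expanding actions: Ergodicity without conformality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that expansion and minimality imply Lebesgue-ergodicity for
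semigroups of $C^{1+\alpha}$ diffeomorphisms of a compact manifold of
any dimension. No conformality or quasi-conformality is assumed. In
fact, it is enough that the Jacobians have modulus of continuity
$o(1/\log(1/t))$, and we determine exactly the moduli for which the
implication holds.
\end{abstract}

\maketitle

\section{Introduction}

A minimal action cannot be broken up topologically, and an ergodic
action cannot be broken up measurably. The first property does not
force the second, even for one analytic diffeomorphism~\cite{Fu61}. The
standard way to pass from one to the other is Sullivan's expansion
strategy~\cite{SS85}: a small neighborhood of a density point of an
invariant set is magnified until it has a definite size. Barrientos,
Fakhari, Malicet and Sarizadeh~\cite{BFMS} formulated the hypothesis
behind this strategy as follows. Throughout, $M$ is a compact connected
Riemannian manifold without boundary, of dimension $d\geq1$, and
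$\lambda$ is its normalized Lebesgue measure. We write
$m(T)=\|T^{-1}\|^{-1}$ for the co-norm of a linear isomorphism $T$.

\begin{definition}
A semigroup $\Gamma$ of $C^1$ diffeomorphisms of $M$ is called
\emph{expanding} if each $z\in M$ admits some $g\in\Gamma$ with
$m(Dg^{-1}(z))>1$.
\end{definition}

A set $A$ is \emph{$\Gamma$-invariant} when $g(A)\subset A$ for each
$g\in\Gamma$. The action is \emph{minimal} when $\emptyset$ and $M$ are
the only closed invariant sets, and \emph{ergodic} when every
measurable invariant set has Lebesgue measure $0$ or $1$. This paper
answers the following question.
\begin{center}
\emph{Is every smooth expanding minimal action ergodic,\\ and how much
smoothness does this require?}
\end{center}

For groups of $C^{1+\alpha}$ circle diffeomorphisms the answer is
affirmative, see Navas~\cite{Na04}. In higher dimension the difficulty
is that an expanded ball may become very eccentric. Theorem~B
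of~\cite{BFMS} gives ergodicity when the maps are $C^{1+\alpha}$ and
\emph{conformal} (see also~\cite{DK07}). Ehsani, Ghane and
Zaj~\cite{EGZ} work without conformality, but assume a finite Markov
partition. The closest result to ours is due to Fakhari, Nassiri and
Rajabzadeh~\cite[Theorem~A]{FNR}. They prove that a minimal group of
$C^{1+\alpha}$ diffeomorphisms is stably ergodic if, for every unit
vector $v\in T_xM$, it has an element $g$ with
\begin{equation}\label{eq:FNR}
 m(Dg(x))>1 \qquad\text{and}\qquad
 \|Dg(x)|_{v^\perp}\|<|\det Dg(x)|^{1/d}.
\end{equation}
The second inequality provides branches of orbits along which balls
stay almost round. We will see that it can be deleted, and that the
H\"older condition can be weakened considerably.

By a \emph{modulus} we mean a continuous, non-decreasing, concave
function $\omega:[0,\infty)\to[0,\infty)$ which vanishes exactly at
$0$. A function $\varphi$ is \emph{$\omega$-continuous} if
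$|\varphi(x)-\varphi(y)|\leq C\omega(\dist(x,y))$ for some constant
$C$. A $C^1$ map is of class $C^{1+\omega}$ if its derivative is
locally $\omega$-continuous in charts. The \emph{Jacobian} of $g$ is
$Jg=|\det Dg|$.

\begin{definition}
A modulus $\omega$ is \emph{subcritical} if
$$
 \liminf_{t\to0}\ \frac{1}{\log\log(1/t)}\int_t^1\frac{\omega(s)}{s}\,ds=0 .
$$
\end{definition}

H\"older moduli are subcritical, and so are Dini moduli (those for
which the integral stays bounded) and all moduli with
$\omega(t)=o(1/\log(1/t))$. A modulus equal to $1/\log(1/t)$ near $0$
is not.

\begin{maintheorem}\label{thmA}
Let $\omega$ be a subcritical modulus, and let $\Gamma$ be a semigroup
of $C^1$ diffeomorphisms of $M$ with $\omega$-continuous Jacobians. If
the action of $\Gamma$ is expanding and minimal, then it is ergodic. In
particular, this holds for all expanding minimal groups and semigroups
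of $C^{1+\alpha}$ diffeomorphisms.
\end{maintheorem}

The Dini condition is the classical hypothesis giving bounded
distortion~\cite{FJ01}. Theorem~\ref{thmA} goes beyond it, and in that
range it seems to be new even on the circle. The $C^1$ examples of
Bowen~\cite{Bo75} and Quas~\cite{Qu96} suggest that some condition on
$\omega$ is needed. Our second result says that subcriticality is
exactly the right one, on every manifold.

\begin{maintheorem}\label{thmB}
If the modulus $\omega$ is not subcritical, then $M$ carries a finitely
generated semigroup of $C^{1+\omega}$ diffeomorphisms whose action is
expanding and minimal but not ergodic.
\end{maintheorem}

These examples are not groups, and we do not know whether the threshold
is also optimal among groups.

By~\cite[Theorem~A]{BFMS}, being expanding and minimal is a $C^1$-open
condition. Conformality is not open when $d\geq2$, but with this
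hypothesis removed we obtain robust ergodicity in all dimensions.

\begin{maincorollary}\label{corC}
Every finite tuple of $C^1$ diffeomorphisms of $M$ generating an
expanding minimal semigroup has a $C^1$-open neighborhood $\mathcal U$
with the following properties.
\begin{enumerate}
\item Each tuple in $\mathcal U$ whose Jacobians are
$\omega$-continuous, for some subcritical $\omega$, generates an
ergodic semigroup. This includes all $C^{1+\alpha}$ tuples in
$\mathcal U$.
\item The tuples generating an ergodic semigroup form a dense
$G_\delta$ subset of $\mathcal U$.
\end{enumerate}
\end{maincorollary}

In Section~\ref{sec:blending} we exhibit an open set of such actions
with no quasi-conformal branches at all, and a group to which the
corollary applies although~\eqref{eq:FNR} fails. We can also describe
what happens without minimality.

\begin{maintheorem}\label{thmD}
Let $\omega$ be subcritical, and let $\Gamma$ be an expanding semigroup
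of $C^1$ diffeomorphisms of $M$ with $\omega$-continuous Jacobians.
\begin{enumerate}
\item The action is ergodic if and only if every closed invariant set
other than $M$ has measure zero.
\item If $\Gamma$ is a group, then $M$ is, up to a null set, a finite
disjoint union of open invariant sets on each of which the action is
ergodic. Hence the action is ergodic if and only if it is topologically
transitive.
\end{enumerate}
\end{maintheorem}

The same method gives ergodicity with isometric coefficients
(Proposition~\ref{prop:metric}). It also removes the Vitali-regularity
assumption from the criterion of~\cite{BFMS} for $C^{1+\alpha}$
blending regions (Theorem~\ref{thm:blending}). Two other lines of work
have hypotheses that are not comparable with ours. One allows
non-expandable points but keeps conformality~\cite{DKN09,BF}. The other
treats volume-preserving actions, which are never expanding in the
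above sense, see~\cite{DDZ} and its references.

Our proof makes no attempt to keep a ball round. We push forward the
uniform measure on a small cube by one strongly expanding map, and we
write the image \emph{exactly} as an average of uniform measures on
cubes. This defines a Markov chain on the set of cubes, for which the
density of an invariant set is superharmonic. When $\omega$ is
subcritical the chain reaches the large cubes, and a minimum principle
finishes the argument. Playing expansion against cutting is familiar
from piecewise expanding maps~\cite{Sa00,Li13} and from the growth
lemmas for billiards~\cite{CM06}. The use of a recurrent Markov chain
to handle non-summable variations, and the series in
Lemma~\ref{lem:series}, come from Berbee's work on $g$-measures and
Gibbs measures~\cite{Be87,Be89}. The Cantor set behind
Theorem~\ref{thmB} is a version of Bowen's~\cite{Bo75}.

\medskip
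\noindent{\bf Plan of the paper:}
Section~\ref{sec:general} collects the tools we use. The central
statement, a local ergodicity theorem, is proved in
Section~\ref{sec:local}. Theorems~\ref{thmA} and~\ref{thmD} and
Corollary~\ref{corC} are deduced from it in Section~\ref{sec:global}.
Section~\ref{sec:sharp} contains the construction for
Theorem~\ref{thmB}, and Section~\ref{sec:blending} treats blending
regions and examples.

\section{General observations on moduli and cubes}\label{sec:general}

If $\omega$ is a modulus, then $\omega(t)/t$ is non-increasing by
concavity, so $\omega(Ct)\leq C\omega(t)$ for $C\geq1$. Hence Lipschitz
functions are locally $\omega$-continuous, and local
$\omega$-continuity survives composition with $C^1$ maps. By the chain
rule, the class of $C^{1+\omega}$ diffeomorphisms is closed under
composition and inversion. So is the class of $C^1$ diffeomorphisms
with locally $\omega$-continuous Jacobian. Subcriticality will be used
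in the following form.

\begin{lemma}\label{lem:series}
Let $0<\delta<1$ and $s_n=\sum_{k=1}^n\omega(\delta^k)$. Then $\omega$
is subcritical if and only if $\sum_{n}e^{-bs_n}=\infty$ for every
$b>0$.
\end{lemma}

\begin{proof}
For $\delta^{n+1}<t\leq\delta^n$, the monotonicity of $\omega$ gives
$$
 s_n\leq\frac1{\log(1/\delta)}\int_t^1\frac{\omega(s)}s\,ds\leq s_n+\omega(1),
$$
while $\log\log(1/t)=\log n+O(1)$. Thus $\omega$ is subcritical if and
only if $\liminf s_n/\log n=0$. In that case, given $b>0$, there are
infinitely many $n$ with $bs_n\leq\frac12\log n$, and for them
$\sum_{k\leq n}e^{-bs_k}\geq\sqrt n$. In the opposite case there is
$c>0$ with $s_n\geq c\log n$ for large $n$, and the series converges
for $b=2/c$.
\end{proof}

Since $\lambda$ is a doubling measure, $M$ has a system of dyadic cubes
in the sense of Christ.

\begin{theorem}[{\cite[Theorem~11]{Ch90}}]\label{thm:christ}
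There are constants $0<\delta<1$, $c_0,\eta>0$ and $C_1,C_2>1$, and for
each $k\geq0$ a family $\mathcal Q_k$ of pairwise disjoint open subsets
of $M$, such that
\begin{itemize}
\item[(Q1)] the union of $\mathcal Q_k$ has full measure;
\item[(Q2)] each element of $\mathcal Q_{k+1}$ lies in an element of
$\mathcal Q_k$;
\item[(Q3)] each $Q\in\mathcal Q_k$ contains a ball of radius
$c_0\delta^k$, and $\diam Q\leq C_1\delta^k$;
\item[(Q4)] for each $Q\in\mathcal Q_k$ and $t>0$,
$$\lambda(\{x\in Q:\dist(x,M\setminus Q)\leq t\delta^k\})\leq C_2t^\eta\lambda(Q).$$
\end{itemize}
\end{theorem}

We fix such a system. The elements of $\mathcal Q_k$ are the
\emph{cubes of generation $k$}, and by (Q3) there are finitely many of
them. A cube $Q$ is always considered together with its generation
$\gen Q$. We write $\lambda_Q$ for the normalized restriction of
$\lambda$ to $Q$.

\begin{lemma}\label{lem:density}
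If $\lambda(E)>0$ and $\varepsilon>0$, there are cubes $Q$ of
arbitrarily large generation with
$\lambda_Q(M\setminus E)<\varepsilon$.
\end{lemma}

\begin{proof}
By (Q1), some Lebesgue density point $x$ of $E$ lies in a cube
$Q_k\in\mathcal Q_k$ for every $k$. By (Q3), $Q_k$ is contained in the
closed ball $\overline B(x,C_1\delta^k)$ and fills a proportion of it
that is bounded away from zero. So
$\lambda_{Q_k}(M\setminus E)\to0$.
\end{proof}

Finally we record the topological results of~\cite{BFMS}. They are used
for Theorem~\ref{thmB} and Corollary~\ref{corC}, but not for
Theorems~\ref{thmA} and~\ref{thmD}.

\begin{theorem}[{\cite[Theorem~A and Section~3]{BFMS}}]\label{thm:BFMS}
The $k$-tuples of $C^1$ diffeomorphisms of $M$ that generate an
expanding minimal semigroup form a $C^1$-open set. Moreover, every
expanding minimal semigroup of $C^1$ diffeomorphisms contains a
finitely generated semigroup with the same two properties.
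\end{theorem}

\section{Local ergodicity of expanding systems}\label{sec:local}

In this section $\omega$ is a fixed subcritical modulus. We say that
$E$ \emph{contains $B$ mod $0$} if $\lambda(B\setminus E)=0$.

\begin{definition}
An \emph{expanding system} is a pair $(X,\mathcal H)$, where
$X\subset M$ is a non-empty compact set and $\mathcal H$ is a family of
$C^1$ diffeomorphisms $h:U_h\to h(U_h)$ between open subsets of $M$,
such that
\begin{enumerate}
\item $h(U_h)\subset X$ and $Jh$ is locally $\omega$-continuous, for
every $h\in\mathcal H$;
\item for every $x\in X$ there is $h\in\mathcal H$ with $x\in U_h$ and
$m(Dh(x))>1$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:local}
For every expanding system $(X,\mathcal H)$ there is $r>0$ with the
following property. If $E\subset M$ is measurable,
$\lambda(E\cap X)>0$ and $h(E\cap U_h)\subset E$ for all
$h\in\mathcal H$, then $E$ contains a ball of radius $r$ mod $0$.
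\end{theorem}

This is the conclusion obtained in~\cite[Theorem~F]{FNR} for
quasi-conformal blenders, now with no covering condition on frames. The
proof takes up the rest of the section.

\subsection{The image of a cube}
Let $\langle\mathcal H\rangle$ be the set of non-empty finite
compositions of maps of $\mathcal H$, each taken on its natural domain.
All of them take values in $X$.

\begin{lemma}\label{lem:kappa}
Given $\kappa>1$, there are $n_0\geq1$ and $H>0$ such that, for every
cube $Q$ which meets $X$ and has $\gen Q\geq n_0$, some
$h\in\langle\mathcal H\rangle$ is defined on $Q$ and satisfies
\begin{equation}\label{eq:good}
 m(Dh(x))\geq\kappa,\qquad
 |\log Jh(x)-\log Jh(y)|\leq H\omega(\dist(x,y))
 \qquad\text{for all }x,y\in Q.
\end{equation}
\end{lemma}

\begin{proof}
By compactness there is $\sigma>1$ such that the open sets
$\{x\in U_h: m(Dh(x))>\sigma\}$, $h\in\mathcal H$, cover $X$. The maps
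take values in $X$ and the co-norm is supermultiplicative. So each
$x\in X$ admits $h\in\langle\mathcal H\rangle$ with $m(Dh(x))>\kappa$.
On a small open neighborhood of $x$ this inequality persists and
$\log Jh$ is $\omega$-continuous. Finitely many such neighborhoods
cover $X$, and we let $H$ be a common constant for them. Every set of
sufficiently small diameter which meets $X$ lies in one of them, so
(Q3) provides $n_0$.
\end{proof}

The next lemma replaces both the control of shapes and the bounded
distortion lemma of the usual argument. What matters is that the first
term on the right of~\eqref{eq:tail} depends on $h$ only through
$\kappa$, however eccentric $h(Q)$ may be.

\begin{lemma}[Decomposition]\label{lem:decomp}
Let $Q\in\mathcal Q_n$ with $n\geq1$, and let $h:Q\to h(Q)$ be a $C^1$
diffeomorphism satisfying~\eqref{eq:good} with $\kappa\geq C_1$. Then
there is a probability vector $p$, carried by the cubes
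$P\subset h(Q)$ with $\gen P\geq n-1$, such that
\begin{equation}\label{eq:mix}
 h_*\lambda_Q=\sum_P p(P)\,\lambda_P
\end{equation}
and, for every $k\geq n-1$,
\begin{equation}\label{eq:tail}
 \sum_{\gen P>k}p(P)\leq C_2\big(C_1\kappa^{-1}\delta^{k-n}\big)^\eta+H\omega(\delta^k).
\end{equation}
\end{lemma}

\begin{proof}
The density $u$ of $h_*\lambda_Q$ vanishes outside $h(Q)$, and
$u(h(x))=1/(\lambda(Q)Jh(x))$ for $x\in Q$. For $k\geq n-1$ put
$$
 u_k=\sum_{P\in\mathcal Q_k}\big(\inf_P u\big)\,\mathbf 1_P .
$$
By (Q1) and (Q2), $0\leq u_k\leq u_{k+1}\leq u$ almost everywhere.

Fix $k\geq n-1$ and let $\rho=C_1\kappa^{-1}\delta^k\leq\delta^k$.
Consider $x\in Q$ such that $\dist(x,M\setminus Q)>\rho$ and $h(x)$
lies in some $P\in\mathcal Q_k$. We claim that
\begin{equation}\label{eq:inside}
 P\subset h(\overline B(x,\rho)).
\end{equation}
Indeed, a point of $P$ is joined to $h(x)$ by a geodesic $\gamma$ of
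length at most $C_1\delta^k=\kappa\rho$. Any initial segment of
$\gamma$ lying in $h(Q)$ is sent by $h^{-1}$ to a curve that starts at
$x$ and has length at most $\rho$. Such a segment therefore lies in
$h(\overline B(x,\rho))$, a compact subset of the open set $h(Q)$.
Hence $\gamma$ never leaves $h(Q)$, and~\eqref{eq:inside} follows.

From~\eqref{eq:inside} and~\eqref{eq:good} we get
$$
 u_k(h(x))\geq e^{-H\omega(\delta^k)}u(h(x))\geq(1-H\omega(\delta^k))\,u(h(x)).
$$
This holds for almost every $x\in Q$ with
$\dist(x,M\setminus Q)>\rho$. By (Q4), the other points of $Q$ have
$\lambda_Q$-measure at most $C_2(\rho\delta^{-n})^\eta$. Consequently
\begin{equation}\label{eq:L1}
 \int(u-u_k)\,d\lambda=\int\Big(1-\frac{u_k\circ h}{u\circ h}\Big)\,d\lambda_Q
 \leq C_2\big(C_1\kappa^{-1}\delta^{k-n}\big)^\eta+H\omega(\delta^k).
\end{equation}
The right-hand side tends to zero as $k\to\infty$, so
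$$
 u=u_{n-1}+\sum_{k\geq n}(u_k-u_{k-1})\qquad\text{almost everywhere.}
$$
Here $u_{n-1}$ is a non-negative constant on each cube of generation
$n-1$, and $u_k-u_{k-1}$ is a non-negative constant on each cube of
generation $k$. Set $p(P)=\int_Pu_{n-1}\,d\lambda$ for
$P\in\mathcal Q_{n-1}$, and $p(P)=\int_P(u_k-u_{k-1})\,d\lambda$ for
$P\in\mathcal Q_k$ with $k\geq n$. Then~\eqref{eq:mix} holds, the
weights add up to $1$, and~\eqref{eq:tail} is~\eqref{eq:L1}. Finally,
$p(P)>0$ forces $\inf_Pu>0$, and hence $P\subset h(Q)$.
\end{proof}

\subsection{A minimum principle}\label{ss:minimum}
We choose the constants in the following order. First take
$\kappa\geq C_1$ so large that
\begin{equation}\label{eq:kappa}
 \sum_{j\geq-1}C_2\big(C_1\kappa^{-1}\delta^{j}\big)^\eta\leq\frac14 .
\end{equation}
Then take $H$ and $n_0$ from Lemma~\ref{lem:kappa}, and increase $n_0$
until
\begin{equation}\label{eq:n0}
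 H\omega(\delta^{n_0})\leq\frac14 .
\end{equation}
Let $\mathcal C$ be the set of cubes which meet $X$ and have generation
at least $n_0$, and let $\mathcal C_0=\mathcal C\cap\mathcal Q_{n_0}$.
The set $\mathcal C_0$ is finite, and it is non-empty because $X$ has
interior. For each $Q\in\mathcal C\setminus\mathcal C_0$, fix a map
$h_Q$ given by Lemma~\ref{lem:kappa}, and let $p_Q$ be the vector given
by Lemma~\ref{lem:decomp}. As $h_Q(Q)\subset X$ and
$\gen Q-1\geq n_0$, the vector $p_Q$ is carried by $\mathcal C$. We
call $F:\mathcal C\to[0,\infty)$ \emph{superharmonic} if
$$
 F(Q)\geq\sum_{P\in\mathcal C}p_Q(P)F(P)
 \qquad\text{for all }Q\in\mathcal C\setminus\mathcal C_0 .
$$

\begin{proposition}\label{prop:min}
Every superharmonic function $F$ satisfies
$\inf_{\mathcal C}F=\min_{\mathcal C_0}F$.
\end{proposition}

\begin{proof}
We build a Lyapunov function, as in the usual recurrence criterion for
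Markov chains. With $s_k$ as in Lemma~\ref{lem:series} and $s_0=0$, let
$$
 v_k=e^{-4Hs_k},\qquad V(n)=\sum_{k=0}^{n-1}v_k .
$$
Since $\omega$ is subcritical, $V(n)\to\infty$. The sequence $v_k$
decreases, and
\begin{equation}\label{eq:telescope}
 v_{k-1}-v_k=v_k\big(e^{4H\omega(\delta^k)}-1\big)\geq4H\omega(\delta^k)v_k .
\end{equation}
Take $Q\in\mathcal C$ of generation $n>n_0$. Exchanging the order of
summation and using~\eqref{eq:tail},
\begin{align*}
 \sum_Pp_Q(P)V(\gen P)-V(n-1)
 &=\sum_{k\geq n-1}v_k\sum_{\gen P>k}p_Q(P)\\
 &\leq v_{n-1}\sum_{k\geq n-1}C_2\big(C_1\kappa^{-1}\delta^{k-n}\big)^\eta\\
 &\qquad+H\omega(\delta^{n-1})v_{n-1}+\sum_{k\geq n}H\omega(\delta^k)v_k .
\end{align*}
By~\eqref{eq:kappa}, \eqref{eq:n0} and~\eqref{eq:telescope}
respectively, each of the last three terms is at most $v_{n-1}/4$.
Since $V(n)=V(n-1)+v_{n-1}$, we obtain
\begin{equation}\label{eq:drift}
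 \sum_Pp_Q(P)V(\gen P)<V(\gen Q)
 \qquad\text{for all }Q\in\mathcal C\setminus\mathcal C_0 .
\end{equation}

Now let $\varepsilon>0$ and $G(Q)=F(Q)+\varepsilon V(\gen Q)$. Each
generation is finite, $F\geq0$ and $V(n)\to\infty$. So $G$ attains its
minimum over $\mathcal C$ at some cube $Q_*$. If
$Q_*\notin\mathcal C_0$, then superharmonicity and~\eqref{eq:drift}
give
$$
 G(Q_*)>\sum_Pp_{Q_*}(P)G(P)\geq G(Q_*),
$$
which is absurd. Thus $Q_*\in\mathcal C_0$, and for every
$Q\in\mathcal C$,
$$
 F(Q)+\varepsilon V(\gen Q)\geq G(Q_*)\geq\min_{\mathcal C_0}F .
$$
It remains to let $\varepsilon\to0$ with $Q$ fixed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $r=c_0\delta^{n_0}$ and $F(Q)=\lambda_Q(M\setminus E)$. For
$Q\in\mathcal C\setminus\mathcal C_0$ we have
$h_Q(E\cap Q)\subset E$. Hence, by~\eqref{eq:mix},
$$
 \sum_Pp_Q(P)F(P)=\lambda_Q\big(h_Q^{-1}(M\setminus E)\big)\leq F(Q),
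$$
and $F$ is superharmonic. Lemma~\ref{lem:density}, applied to
$E\cap X$, shows that $\inf_{\mathcal C}F=0$. By
Proposition~\ref{prop:min}, $F(P)=0$ for some $P\in\mathcal C_0$. By
(Q3), this cube contains a ball of radius $r$.
\end{proof}

\section{Ergodicity of expanding actions}\label{sec:global}

\subsection{Proof of Theorems~\ref{thmA} and~\ref{thmD}}
Under the hypotheses of either theorem, $X=M$ and
$\mathcal H=\{g^{-1}:g\in\Gamma\}$ form an expanding system. If $A$ is
$\Gamma$-invariant, then $g^{-1}(M\setminus A)\subset M\setminus A$ for
every $g\in\Gamma$. So Theorem~\ref{thm:local} provides $r>0$ such that
\begin{equation}\label{eq:ball}
 \parbox{0.8\textwidth}{for every measurable $\Gamma$-invariant set $A$
 with $\lambda(A)<1$ there is an open ball $B$ of radius $r$ with
 $\lambda(A\cap B)=0$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $A$ and $B$ be as in~\eqref{eq:ball}. The complement of
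$\bigcup_{g\in\Gamma}g^{-1}(B)$ is closed, invariant and different from
$M$, so it is empty by minimality. By compactness,
$M=g_1^{-1}(B)\cup\dots\cup g_\ell^{-1}(B)$ for some $g_i\in\Gamma$.
The invariance of $A$ gives $A\subset\bigcup_ig_i^{-1}(A\cap B)$, and
therefore $\lambda(A)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
(1) A closed set other than $M$ has measure less than $1$, so the
condition is necessary. Conversely, let $A$ be measurable and invariant
with $\lambda(A)<1$. The support of $\lambda|_A$ is closed and
invariant, and by~\eqref{eq:ball} it is not $M$. If it has measure
zero, then so does $A$.

(2) For a group, complements of invariant sets are invariant. Thus,
by~\eqref{eq:ball}, every invariant set of positive measure contains a
ball of radius $r$ mod $0$, and the measures of such sets are bounded
away from zero. Take a partition $M=E_1\cup\dots\cup E_N$ into
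invariant sets of positive measure with $N$ maximal. The action on each
$E_i$ is then ergodic. Let $O_i$ be the union of all open sets
contained in $E_i$ mod $0$. It is open, invariant and non-empty. It is
contained in $E_i$ mod $0$, because countably many of those sets cover
it. By ergodicity, $O_i$ and $E_i$ differ by a null set. The sets $O_i$
are pairwise disjoint, since their intersections are open and null.

Topological transitivity forces $N=1$. Conversely, if the action is
ergodic, every non-empty open invariant set has full measure and so is
dense.
\end{proof}

\subsection{Robust and generic ergodicity}

\begin{proof}[Proof of Corollary~\ref{corC}]
By Theorem~\ref{thm:BFMS}, there is an open neighborhood $\mathcal U$
consisting of tuples that generate expanding minimal semigroups.
Item~(1) follows from Theorem~\ref{thmA}. Smooth tuples are dense in
$\mathcal U$, so for item~(2) it suffices to show that the non-ergodic
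tuples form an $F_\sigma$ set.

Let $\mathcal K=\{\varphi\in L^\infty(\lambda):0\leq\varphi\leq1\}$,
which is compact and metrizable in the weak$^*$ topology. A tuple
$(f_i)$ is non-ergodic if and only if some non-constant
$\varphi\in\mathcal K$ satisfies $\varphi\circ f_i\geq\varphi$ almost
everywhere, for all $i$. In one direction, take the indicator function
of an invariant set. In the other, take a set $\{\varphi>t\}$ of
intermediate measure and add to it its countably many images, which
does not change its measure. The inequalities
$\varphi\circ f_i\geq\varphi$ amount to
$$
 \int\varphi\cdot(\psi\circ f_i^{-1})\,Jf_i^{-1}\,d\lambda\geq\int\varphi\,\psi\,d\lambda
 \qquad\text{for all $i$ and all continuous }\psi\geq0,
$$
so they define a closed subset $\mathcal Z$ of
$\mathcal U\times\mathcal K$. The non-constant functions form an open
subset of $\mathcal K$, which is a countable union of compact sets
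$\mathcal K_j$. The projection of
$\mathcal Z\cap(\mathcal U\times\mathcal K_j)$ to $\mathcal U$ is
closed, and the union of these projections is the set of non-ergodic
tuples.
\end{proof}

\subsection{Isometric coefficients}
The minimum principle yields more than ergodicity. For groups, the
following property is known as ergodicity with isometric coefficients.
It is a form of weak mixing for non-singular actions, see~\cite{GW16}.

\begin{proposition}\label{prop:metric}
Let $\Gamma$ be expanding and minimal, with the regularity of
Theorem~\ref{thmA}. Let $(Y,\varrho)$ be a separable metric space and
$\Phi:M\to Y$ a measurable map. Suppose that for each $g\in\Gamma$
there is a bijective isometry $R_g$ of $Y$ with
$\Phi\circ g=R_g\circ\Phi$ almost everywhere. Then $\Phi$ is constant
almost everywhere.
\end{proposition}

\begin{proof}
Replacing $\varrho$ by $\min\{\varrho,1\}$, we assume $\varrho\leq1$.
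We use the notation of \S\ref{ss:minimum} for the expanding system
$(M,\{g^{-1}:g\in\Gamma\})$, and set
$$
 F(Q)=\inf_{y\in Y}\int\varrho(\Phi,y)\,d\lambda_Q .
$$
If $h_Q=g^{-1}$, then for every $y\in Y$, by~\eqref{eq:mix},
$$
 \int\varrho(\Phi,y)\,d\lambda_Q=\int\varrho(\Phi\circ h_Q,R_g^{-1}y)\,d\lambda_Q
 \geq\sum_Pp_Q(P)F(P).
$$
So $F$ is superharmonic. Given $\varepsilon>0$, separability provides a
ball of radius $\varepsilon$ in $Y$ whose preimage has positive
measure. Lemma~\ref{lem:density} then gives $Q\in\mathcal C$ with
$F(Q)\leq2\varepsilon$. By Proposition~\ref{prop:min}, $F(P)=0$ for
some cube $P$. Since
$$
 \iint\varrho(\Phi(x),\Phi(x'))\,d\lambda_P(x)\,d\lambda_P(x')\leq2F(P),
$$
the map $\Phi$ is almost everywhere constant on $P$, and hence on each
open set $g^{-1}(P)$ with $g\in\Gamma$. Finitely many of these sets
cover $M$ by minimality, and $M$ is connected.
\end{proof}

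\section{Non-ergodic expanding actions}\label{sec:sharp}

In this section $\omega$ is a modulus which is not subcritical.

\subsection{A Cantor set of positive measure}
By Lemma~\ref{lem:series} with $\delta=1/4$, there is $b>0$ such that
the numbers $\varepsilon_k=\min\{b\,\omega(4^{-k}),\log2\}$ satisfy
$\sum_ne^{-\varepsilon_1-\dots-\varepsilon_n}<\infty$. Note that the
truncation affects only finitely many $k$. For $n\geq0$ put
$$
 a_n=c\,2^{-n}e^{-\varepsilon_1-\dots-\varepsilon_n},
 \qquad\text{with $c$ chosen so that}\quad\sum_{n\geq0}2^na_n=\frac12 .
$$
Then $0<c<1$ and $a_n\geq c\,4^{-n}$, whence
\begin{equation}\label{eq:eps}
 \varepsilon_{n+1}\leq b\,\omega(4^{-n})\leq(b/c)\,\omega(a_n).
\end{equation}

We define intervals $I_w$, indexed by finite words in $\{0,1\}$,
starting from $I_\emptyset=[0,1]$. If $w$ has length $n$, remove from
the middle of $I_w$ an open interval $G_w$ of length $a_n$, and call
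the remaining left and right pieces $I_{w0}$ and $I_{w1}$. This is
possible because $I_w$ has length
$2^{-n}(1-\sum_{k<n}2^ka_k)>a_n$. The Cantor set
$K=[0,1]\setminus\bigcup_wG_w$ has measure $1/2$, and $K\cap I_w$ has
measure $2^{-n-1}$.

\begin{lemma}\label{lem:psi}
For $j=0,1$ there is an increasing $C^{1+\omega}$ diffeomorphism
$\psi_j:[0,1]\to I_j$ such that $\psi_j(I_w)=I_{jw}$ for all $w$ and
$\psi_j'=1/2$ on $K$.
\end{lemma}

\begin{proof}
Let $\zeta=1/2$ on $K$. On a gap $G_w=(q,q+a_n)$, where $w$ has length
$n$, let
$$
 \zeta(q+ta_n)=\frac12-3\big(1-e^{-\varepsilon_{n+1}}\big)\,t(1-t),\qquad0<t<1 .
$$
Then $\zeta\geq1/8$ and
$\int_{G_w}\zeta=\frac12a_ne^{-\varepsilon_{n+1}}=a_{n+1}$. For
$x,y\in\overline{G_w}$, inequality~\eqref{eq:eps} and the monotonicity
of $\omega(t)/t$ give
$$
 |\zeta(x)-\zeta(y)|\leq3\varepsilon_{n+1}\frac{|x-y|}{a_n}\leq\frac{3b}{c}\,\omega(|x-y|).
$$
If $x<y$ are not in the same gap, we compare them with the first and
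last points of $K\cap[x,y]$, and obtain the same bound with $6b/c$.
Thus $\zeta$ is $\omega$-continuous.

Put $\psi_j(x)=\min I_j+\int_0^x\zeta$. The integral of $\zeta$ over
$G_w$ is the length of $G_{jw}$, and its integral over $K\cap I_w$ is
the measure of $K\cap I_{jw}$. So its integral over $I_w$ is the length
of $I_{jw}$, and $\psi_j(I_w)=I_{jw}$ by induction on the length of
$w$.
\end{proof}

For $w=w_1\dots w_n$, the map
$\psi_w=\psi_{w_1}\circ\dots\circ\psi_{w_n}$ sends $[0,1]$ onto $I_w$
and $K$ onto $K\cap I_w$, and its derivative on $K$ is $2^{-n}$.

We also need an elementary extension property. Consider a strictly
increasing map from a finite disjoint union of compact subintervals of
$[0,1]$ into $[0,1]$, which is $C^{1+\omega}$ with positive derivative
on each of them. It extends to a $C^{1+\omega}$ diffeomorphism of
$\mathbb R$ equal to the identity outside $[-1,2]$. To see this, fill
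each complementary interval in $[-1,2]$ with a smooth diffeomorphism
having the required values and derivatives at the endpoints. In the
same way, orientation-preserving $C^{1+\omega}$ embeddings of two
disjoint compact arcs of the circle, with disjoint images, extend to an
orientation-preserving $C^{1+\omega}$ diffeomorphism of the circle.

\subsection{Proof of Theorem~\ref{thmB}}
Identify an open subset of $M$ with $\mathbb R^d$ by a smooth chart.
Let $E=K^d$ and $A=M\setminus E$. The set $A$ is open and dense, and
$0<\lambda(A)<1$. Let $\Gamma$ be the semigroup of all $C^{1+\omega}$
diffeomorphisms $g$ of $M$ with $g^{-1}(E)\subset E$. Then $A$ is
$\Gamma$-invariant, so no sub-semigroup of $\Gamma$ is ergodic. By
Theorem~\ref{thm:BFMS}, it suffices to prove that $\Gamma$ is expanding
and minimal.

We use two kinds of elements. First, $\Gamma$ contains all smooth
diffeomorphisms with compact support in $A$. Second, let $\theta$ be a
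$C^{1+\omega}$ diffeomorphism of $\mathbb R$, equal to the identity
outside $[-1,2]$, with $\theta(K)\subset K$. Fix a smooth compactly
supported function $\chi:\mathbb R^{d-1}\to[0,1]$ equal to $1$ near
$[0,1]^{d-1}$, with $\chi=1$ if $d=1$. Let $\theta^{(i)}$ be the map
that replaces the coordinate $x_i$ by
$$
 x_i+\chi\big((x_l)_{l\neq i}\big)\,(\theta(x_i)-x_i)
$$
and keeps the others. This expression has positive derivative in $x_i$.
Hence $\theta^{(i)}$ is a compactly supported $C^{1+\omega}$
diffeomorphism of $\mathbb R^d$, which we extend to $M$ by the
identity. It maps $E$ into $E$, so its inverse belongs to $\Gamma$.

\smallskip
\emph{The action is expanding.} At points of $A$ the elements of the
first kind suffice. Let $z=(z_1,\dots,z_d)\in E$. Given $i$, let $w$ be
the word of length $3$ with $z_i\in I_w$. On the eight intervals $I_v$
with $v$ of length $3$, define
$$
 \theta_i=\begin{cases}
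 \psi_{00}&\text{if $I_v$ is to the left of $I_w$},\\
 \psi_{01}\circ\psi_w^{-1}&\text{if $v=w$},\\
 \psi_1&\text{if $I_v$ is to the right of $I_w$}.
 \end{cases}
$$
This map is strictly increasing, and we extend it to $\mathbb R$ as
above. Then $\theta_i(K)\subset K$ and $\theta_i'(z_i)=2$. So
$h=\theta_1^{(1)}\circ\dots\circ\theta_d^{(d)}$ satisfies
$h^{-1}\in\Gamma$ and $Dh(z)=2\,\mathrm{Id}$ in the chart. Since
$h(z)\in E$, we can repeat the construction and obtain $g\in\Gamma$
with $Dg^{-1}(z)=2^n\,\mathrm{Id}$, for any $n$. The Euclidean and
Riemannian norms are comparable over $E$, so $m(Dg^{-1}(z))>1$ for
large $n$.

\smallskip
\emph{The action is minimal.} The elements of the first kind act
transitively on each connected component of the dense set $A$. So it is
enough to show that every orbit meets every component. Let $A_0$ be the
component containing the connected set $M\setminus[0,1]^d$.

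Every orbit meets $A_0$. Indeed, given $x\in[0,1]^d$, choose $j$ with
$x_1\notin I_j$ and let $\theta$ be an extension of $\psi_j$. Then
$x\notin\theta^{(1)}([0,1]^d)$, so the inverse of $\theta^{(1)}$ sends
$x$ into $A_0$.

Suppose that $d\geq2$. A point of $A\cap[0,1]^d$ has a coordinate
outside $K$, and by varying another coordinate it can leave $[0,1]^d$
within $A$. Thus $A=A_0$, and we are done.

Suppose that $d=1$. Then $M$ is a circle, and the other components of
$A$ are the gaps. Given $G_w=(q,q')$, take an orientation-preserving
$C^{1+\omega}$ diffeomorphism $h$ of the circle equal to $\psi_1$ on
$[0,q]$ and to $\psi_0$ on $[q',1]$. Then $h(K)\subset K$, so
$h^{-1}\in\Gamma$. The image $h(G_w)$ is the positively oriented arc
from $\psi_1(q)\in I_1$ to $\psi_0(q')\in I_0$, which contains $A_0$.
Hence $h^{-1}(A_0)\subset G_w$, and every orbit meets $G_w$. \qed

\section{Blending regions and examples}\label{sec:blending}

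\subsection{Ergodicity from blending regions}
Following~\cite[Section~6]{BFMS}, a non-empty open set $B$ is a
\emph{blending region} for $\Gamma$ if
$\overline B\subset g_1(B)\cup\dots\cup g_k(B)$ for some
$g_i\in\Gamma$ that restrict to contractions $\overline D\to D$, where
$D$ is an open neighborhood of $\overline B$. It is \emph{globalized}
if $M$ is covered by finitely many sets $g(B)$, and also by finitely
many sets $g^{-1}(B)$, with $g\in\Gamma$. A semigroup of $C^1$
diffeomorphisms with a globalized blending region acts minimally
\cite[Theorem~6.2]{BFMS}. Ergodicity is obtained in
\cite[Theorem~6.7]{BFMS} under bounded distortion and
Vitali-regularity, the latter being a roundness condition on the images
of the attractor of the $g_i$. The next result assumes neither.

\begin{theorem}\label{thm:blending}
Let $\Gamma$ be a semigroup of $C^1$ diffeomorphisms of $M$ with a
globalized blending region $B$. If the Jacobians of the contractions
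$g_1,\dots,g_k$ are $\omega$-continuous on $B$ for some subcritical
$\omega$, then the action of $\Gamma$ is ergodic.
\end{theorem}

\begin{proof}
The set $X=\overline B$ and the maps $g_i^{-1}:g_i(B)\to B$ form an
expanding system. Let $A$ be a measurable invariant set with
$\lambda(A)<1$, and let $E=M\setminus A$. As $B$ is globalized,
$\lambda(E\cap g(B))>0$ for some $g\in\Gamma$. Since
$g^{-1}(E)\subset E$, we get $\lambda(E\cap B)>0$. By
Theorem~\ref{thm:local}, $E$ contains a ball mod $0$. Minimality now
gives $\lambda(A)=0$, as in the proof of Theorem~\ref{thmA}.
\end{proof}

\subsection{Actions far from conformal}
We end with two examples to which Corollary~\ref{corC} applies, and in
which expanded balls cannot be kept round.

\begin{example}
Let $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and
let $\phi$ be a smooth diffeomorphism of $\mathbb R/\mathbb Z$ with
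$\phi(0)=0$ and $0<\phi'(0)<1/(2\|L\|)$. The diffeomorphism
$f=L\circ(\phi\times\phi)$ of $\mathbb T^2$ satisfies $m(Df^{-1})>2$ on
some ball $B(0,2\varepsilon)$. Take an $\varepsilon$-dense set
$\{y_1,\dots,y_k\}\subset\mathbb T^2$ and put $f_i=f+y_i$. Then
$m(Df_i^{-1})>2$ on $B(y_i,2\varepsilon)$, so the $f_i$ generate an
expanding semigroup.

Minimality follows by the argument of~\cite[Theorem~3.1]{BFMS}. Let $Z$
be a non-empty closed invariant set, and let $y$ be a point at maximal
distance $\rho$ from $Z$. All orbits are $\varepsilon$-dense, so
$\rho\leq\varepsilon$ and $B(y,\rho)\subset B(y_i,2\varepsilon)$ for
some $i$. If $\rho>0$, then $f_i^{-1}(B(y,\rho))$ misses $Z$ and
contains a ball of radius $2\rho$, which is impossible. So
$Z=\mathbb T^2$.

The entries of the matrices $Df_i(x)$ lie in a compact subset of
$(0,\infty)$, and this remains true after a $C^1$-small perturbation.
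Such matrices uniformly contract the Hilbert metric of the positive
quadrant. So a product $T$ of $n$ of them sends the two coordinate axes
to lines making an exponentially small angle. The sine of this angle is
at least $m(T)/\|T\|$. Hence $\|T\|/m(T)=\|T^{-1}\|/m(T^{-1})$ grows
exponentially with $n$. We thus have a $C^1$-open set of tuples whose
$C^{1+\alpha}$ members are all ergodic, although neither the semigroup
nor its inverse has an infinite quasi-conformal branch.
\end{example}

\begin{example}
Let $\Gamma$ be a cocompact lattice in $\mathrm{PU}(2,1)$, acting on
the round sphere $\mathbb S^3$, the boundary of the complex hyperbolic
plane. It is classical that this action is minimal. It is also
expanding. Indeed, given $z$, take a loxodromic
$a\in\mathrm{PU}(2,1)$ with repelling fixed point $z$, and write
$a^n=c_n\gamma_n$ with $\gamma_n\in\Gamma$ and $c_n$ in a fixed compact
set. Then $m(D\gamma_n(z))\to\infty$.

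Each $Dg(x)$ preserves the standard contact distribution. It scales the
contact plane conformally by some factor $s$, and it scales the
quotient line by $s^2$. Thus $|\det Dg(x)|=s^4$ and
$\|Dg(x)\|/m(Dg(x))\geq s\geq m(Dg(x))$. If $m(Dg(x))>1$ and $v$ lies
in the contact plane, then $\|Dg(x)|_{v^\perp}\|\geq s^2>s^{4/3}$,
so~\eqref{eq:FNR} fails. Nevertheless, by Corollary~\ref{corC}, any
$C^{1+\alpha}$ diffeomorphisms sufficiently $C^1$-close to a finite
symmetric generating set of $\Gamma$ act ergodically, whether or not
they satisfy the relations of $\Gamma$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BF} P.~G.~Barrientos and A.~Fakhari, \emph{Ergodicity of
non-autonomous discrete systems with non-uniform expansion},
arXiv:1811.08922.

\bibitem{BFMS} P.~G.~Barrientos, A.~Fakhari, D.~Malicet and
A.~Sarizadeh, \emph{Expanding actions: minimality and ergodicity},
Stoch. Dyn. \textbf{17} (2017); arXiv:1307.6054.

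\bibitem{Be87} H.~Berbee, \emph{Chains with infinite connections:
uniqueness and Markov representation}, Probab. Theory Related Fields
\textbf{76} (1987), 243--253.

\bibitem{Be89} H.~Berbee, \emph{Uniqueness of Gibbs measures and
absorption probabilities}, Ann. Probab. \textbf{17} (1989), 1416--1431.

\bibitem{Bo75} R.~Bowen, \emph{A horseshoe with positive measure},
Invent. Math. \textbf{29} (1975), 203--204.

\bibitem{CM06} N.~Chernov and R.~Markarian, \emph{Chaotic billiards},
Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem{Ch90} M.~Christ, \emph{A $T(b)$ theorem with remarks on
analytic capacity and the Cauchy integral}, Colloq. Math.
\textbf{60/61} (1990), 601--628.

\bibitem{DK07} B.~Deroin and V.~Kleptsyn, \emph{Random conformal
dynamical systems}, Geom. Funct. Anal. \textbf{17} (2007), 1043--1105.

\bibitem{DKN09} B.~Deroin, V.~Kleptsyn and A.~Navas, \emph{On the
question of ergodicity for minimal group actions on the circle}, Mosc.
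Math. J. \textbf{9} (2009), 263--303.

\bibitem{DDZ} J.~DeWitt, D.~Dolgopyat and Z.~Zhang, \emph{Ergodicity of
(co)expanding on average random dynamical systems}, arXiv:2605.21199.

\bibitem{EGZ} A.~Ehsani, F.~H.~Ghane and M.~Zaj, \emph{On ergodicity of
mostly expanding semi-group actions}, arXiv:1505.03367.

\bibitem{FNR} A.~Fakhari, M.~Nassiri and H.~Rajabzadeh, \emph{Stable
local dynamics: expansion, quasi-conformality and ergodicity},
arXiv:2102.09259.

\bibitem{FJ01} A.~Fan and Y.~Jiang, \emph{On Ruelle--Perron--Frobenius
operators. I. Ruelle theorem}, Comm. Math. Phys. \textbf{223} (2001),
125--141.

\bibitem{Fu61} H.~Furstenberg, \emph{Strict ergodicity and
transformation of the torus}, Amer. J. Math. \textbf{83} (1961),
573--601.

\bibitem{GW16} E.~Glasner and B.~Weiss, \emph{Weak mixing properties
for non-singular actions}, Ergodic Theory Dynam. Systems \textbf{36}
(2016), 2203--2217.

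\bibitem{Li13} C.~Liverani, \emph{Multidimensional expanding maps with
singularities: a pedestrian approach}, arXiv:1110.2001.

\bibitem{Na04} A.~Navas, \emph{Sur les groupes de diff\'eomorphismes du
cercle engendr\'es par des \'el\'ements proches des rotations},
Enseign. Math. \textbf{50} (2004), 29--68.

\bibitem{Qu96} A.~Quas, \emph{Non-ergodicity for $C^1$ expanding maps
and $g$-measures}, Ergodic Theory Dynam. Systems \textbf{16} (1996),
531--543.

\bibitem{Sa00} B.~Saussol, \emph{Absolutely continuous invariant
measures for multidimensional expanding maps}, Israel J. Math.
\textbf{116} (2000), 223--248.

\bibitem{SS85} M.~Shub and D.~Sullivan, \emph{Expanding endomorphisms
of the circle revisited}, Ergodic Theory Dynam. Systems \textbf{5}
(1985), 285--289.

\end{thebibliography}

\end{document}
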